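\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Claim}[Theorem]{Claim}
\newtheorem{Assumption}[Theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathrm e}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfq}{\mathsf q}
\newcommand{\sfd}{\mathsf d}
\newcommand{\ep}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}

\title[Sharp regularity of biased random walks]{Sharp regularity of biased random walks among random conductances in dimension $d\geq 2$}
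\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider random walks among i.i.d.\ uniformly elliptic conductances on $\Z^d$, $d\ge2$, driven by an external field $h\in\R^d$, in discrete and in continuous time. We prove that the velocity $v(h)$ and the diffusion matrix $\Sigma(h)$ are analytic for $h\neq0$, that $v$ is of class $C^d$, and that $\Sigma$ is of class $C^{d-1}$. We compute their leading singular terms at $h=0$. These have order $|h|^{d+1}$ and $|h|^d$, with an extra logarithm when $d$ is even. For every non-constant conductance law, $\Sigma$ has no derivative of order $d$ at the origin and, in continuous time, $v$ has none of order $d+1$. In the plane the diffusivity along the field increases like $|h|^2\log(1/|h|)$. The results follow from an asymptotic formula for the long time tails of the cumulants of the walk, which is uniform in the field and needs no smallness of the disorder.

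\bigskip
\noindent\emph{AMS subject classification}: 60K37, 35B27, 82D30.
\end{abstract}

\maketitle

\section{Introduction}

Linear response theory describes the effect of a weak external field on a system to first order in the field. For a particle in a periodic medium the expansion can be continued to all orders, since velocity and diffusivity are analytic functions of the field. In a disordered medium one would like to know how far the expansion goes and what stops it.

In dimension one this question was studied by Faggionato and Salvi \cite{FS} by means of explicit series. For the discrete time walk among i.i.d.\ conductances they found that, at zero field, the velocity has one derivative but not two, while the diffusivity is continuous but in general not differentiable. In continuous time the velocity is analytic. Their work was motivated by the non-rigorous analysis of hopping transport in \cite{N1,N2}, which predicts a singular diffusivity for $d=1$ and a smooth one for $d=2,3$.

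In this paper we show that, for the random conductance model, disorder produces a singularity in every dimension. We determine its order and its amplitude. Each additional dimension gives exactly one additional derivative.

\smallskip

We first recall what is known for $d\geq2$. For a nonzero field the law of large numbers and the central limit theorem (CLT) are proved in \cite{S}, and the derivative of the speed is studied in \cite{BGN}. At zero field the existence of the first derivative of the velocity is the content of the Einstein relation, proved in \cite{GMP} for diffusions and in \cite{GGN} for conductances. For diffusions, continuity of the diffusion matrix is shown in \cite{MP}, and an error of order $|h|^{1+\beta}$ in the Einstein relation, for some small $\beta>0$, was recently obtained in \cite{BX}. On Galton--Watson trees the speed is analytic in the ballistic regime \cite{BT}. In the physics literature, singular terms in the response of the planar lattice Lorentz gas have been computed to first order in the density of obstacles \cite{LF1,LF2}. At zero field, mode coupling theory \cite{EMDB} predicts a tail of order $t^{-d/2-1}$ for the velocity autocorrelation, with an amplitude given by the fluctuations of the effective coefficients. An upper bound of this order follows from \cite{GNO}. We are not aware of earlier rigorous work that identifies a singular term of the response for $d\geq 2$.

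\smallskip

Our results and the plan of the paper are as follows. Section \ref{sec:models} introduces the walks and the constants that enter the amplitudes. Section \ref{sec:main} contains the main results. Theorem \ref{thm:exp} writes the velocity, the diffusion matrix and the other cumulants of order at most $d+1$ as an explicit singular function plus a more regular remainder. Theorem \ref{thm:sharp} shows that the singular function does not vanish. This is proved for every non-constant law in the case of the diffusion matrix (both models) and of the continuous time velocity. For the discrete time velocity we compute the amplitude for every law, but we prove that it is nonzero only for small ellipticity contrast (see Remark \ref{rem:open}).

Section \ref{sec:tails} deals with long time tails. Theorem \ref{thm:tail} establishes the mode coupling formula, uniformly in the field, and Theorem \ref{thm:exp} follows by integrating it in time. Working with time derivatives is what allows us to reach order $d+1$ with first order correctors only. The regular terms of the expansion are produced at short times and are invisible in the tail. Moreover, the tail is the covariance of two small random variables, one for the walk and one for its time reversal, and each of them is needed only to leading order. The key estimate is proved in Sections \ref{sec:hom} and \ref{sec:key}. The Appendix contains an interpolation lemma, heat kernel bounds and a renewal argument.

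Several ideas come from the theory without field. Splitting a time interval in two halves and closing a variance estimate through Duhamel's formula go back to \cite{GNO}. Two-scale expansions are inserted in a covariance formula in \cite{MoO,DGO}, and \cite{CJOX} identifies in a related way the error of order $L^{-d}$ caused by periodizing the medium. Our renewal structure uses coin tossing as in \cite{CZ,GMP,GGN}, and a decomposition into irreducible pieces as in Ornstein--Zernike theory (see e.g.\ \cite{IV}).

\section{Models}\label{sec:models}

\subsection{Assumptions on the environment}
We write an edge of $\Z^d$ as $e=(e^-,e^+)$, where $\vec e:=e^+-e^-$ is a vector of the canonical basis. Its conductance is denoted by $c_e$, or by $c_{xy}$ if its endpoints are $x,y$. The following is always in force.

\begin{Assumption}
We have $d\geq2$. Under $\P$ the conductances are i.i.d.\ with values in $[c_*,1]$, where $c_*>0$.
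\end{Assumption}

We write $\E$ for the expectation and $\|\cdot\|_p$ for the norm of $L^p(\P)$. The letters $C,c$ denote positive constants that may change from line to line.

\subsection{Discrete and continuous time random walks}
Fix $h\in\R^d$. The discrete time walk $X$ jumps from $x$ to a neighbor $y$ with probability proportional to $c_{xy}\e^{h\cdot(y-x)}$. The continuous time walk uses these numbers as jump rates. To treat both at once, let $Y$ be the walk with rates $c_{xy}\e^{h\cdot(y-x)}/m(x)$, where
\[
m(x):=\begin{cases}1&\text{in the continuous time model},\\ \sum_{y\sim x}c_{xy}\e^{h\cdot(y-x)}&\text{in the discrete time model.}\end{cases}
\]
In the second case $Y$ is the walk $X$ run by an independent Poisson clock. We denote by $P_x,E_x$ the quenched law and expectation, and by $\bar m$ the value of $\E[m(0)]$ at $h=0$. For a multi-index $\alpha\neq0$ we set
\[
Z(t,\theta,h):=\E\big[m(0)E_0[\e^{\theta\cdot Y_t}]\big],\qquad
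\Gamma_\alpha(h):=\lim_{t\to\infty}\frac1t\,\partial_\theta^\alpha\log Z(t,0,h).
\]
The velocity $v(h)$ and the diffusion matrix $\Sigma(h)$ are formed by the $\Gamma_\alpha(h)$ with $|\alpha|=1$ and $|\alpha|=2$, respectively. They are the centering and the covariance in the annealed CLT for $Y$, with or without the weight $m(0)$. For $h=0$ this is classical \cite{DFGW}, and for $h\ne0$ see Remark \ref{rem:clt}. The walk $X$ also satisfies an annealed CLT \cite{DFGW,S}, and conditioning on the Poisson clock gives
\begin{equation}\label{poisson}
v_X=v,\qquad \Sigma_X=\Sigma-v\otimes v .
\end{equation}
By symmetry $v$ is odd and $\Sigma$ is even.

\subsection{Harmonic coordinates}
Let $\nabla f(e):=f(e^+)-f(e^-)$, let $\nabla^*$ be the adjoint of $\nabla$, and let $A:=\nabla^*c\nabla$. We use two known facts from quantitative homogenization. They hold for all $p<\infty$, with constants depending only on $d,c_*,p$.

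\smallskip
\noindent(F1) (\cite{GO,GNO}; see \cite{DGO} for this form.) There is a random $\phi:\Z^d\to\R^d$, with $\phi(0)=0$ and with stationary centered gradient, such that $\chi(x):=x+\phi(x)$ satisfies $A\chi=0$ and
\[
\|\nabla\phi(e)\|_p\le C,\qquad \|\phi(x)\|_p\le C\log^{1/2}(2+|x|).
\]
Define $\bar a>0$ by $\E[c_e\nabla\chi(e)]=\bar a\,\vec e$, and let $\sfq(e):=c_e\nabla\chi(e)-\bar a\,\vec e$, so that $\nabla^*\sfq=0$. Each component of $\sfq$ is the discrete divergence of a field with stationary gradient (the flux corrector) that obeys the same bounds as $\phi$.

\smallskip
\noindent(F2) (\cite[Theorem 1 and Lemma 1]{MaO}.) The gradient $G_e(y):=G(e^+,y)-G(e^-,y)$ of the Green function of $A$, which solves $AG_e=\delta_{e^+}-\delta_{e^-}$, satisfies
\[
\|G_e(y)\|_p\le C(1+|y-e^-|)^{1-d},\qquad \|\nabla G_e(e')\|_p\le C(1+|e'^-- e^-|)^{-d}.
\]

\smallskip
We set $b:=\bar a/\bar m$. Then $\Sigma(0)=2b\,\mathrm{Id}$ \cite{DFGW}.

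\begin{Lemma}\label{lem:interior}
Let $e$ be an edge, $r\geq1$, and let $B$ be the ball of radius $r$ around $e^-$. There is a random variable $\mathcal X$, with all moments bounded uniformly in $r$ and $e$, such that for every $f:\Z^d\to\R$
\[
|\nabla f(e)|\le \mathcal X\Big(r^{-1}\max_B|f|+r\max_B|Af|\Big).
\]
\end{Lemma}
\begin{proof}
We may assume $r\geq 20$. Let $\zeta$ be a cutoff equal to $1$ on $B/4$ and to $0$ outside $B/2$ (concentric balls), with $|\nabla\zeta|\le C/r$. Test the equation for $G_e$ with $\zeta f$. Writing a bar for the mean over the two endpoints of an edge, we get
\[
\nabla f(e)=\sum_y\zeta\, G_e\,Af+\sum_{e'}c_{e'}\nabla\zeta\,\big(\bar f\,\nabla G_e-\bar G_e\nabla f\big).
\]
By Caccioppoli's inequality, $(r^{-d}\sum_{2B/3}|\nabla f|^2)^{1/2}$ is at most $C$ times the bracket in the statement. So we can take
\[
\mathcal X=C\Big(r^{-1}\sum_B|G_e|+{\sum}'|\nabla G_e|+\big(r^{d-2}{\sum}'\bar G_e^2\big)^{1/2}\Big),
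\]
where $\sum'$ runs over the support of $\nabla\zeta$. Its moments are bounded by (F2).
\end{proof}

\subsection{Fluctuations of the effective coefficients}
A superscript $e$ means that $c_e$ has been replaced by an independent copy $c_e'$. We write $\E'$ for the expectation over $c'_e$, and $\Delta_eF:=\E'[F-F^e]$. Every $F\in L^2(\P)$ has an orthogonal (Hoeffding) decomposition $F=\sum_IF_I$ over finite sets of edges, with $\Delta_eF=\sum_{I\ni e}F_I$. On centered variables define $\cN^{-1}F:=\sum_{I\neq\emptyset}F_I/|I|$. This is a positive and injective contraction, and
\begin{equation}\label{cov}
\Cov(F,F')=\sum_e\E\big[\Delta_eF\;\cN^{-1}\Delta_eF'\big].
\end{equation}
Revealing the edges one at a time and using Burkholder's inequality, one also has
\begin{equation}\label{burk}
\|F-\E F\|_p\le C_p\Big(\sum_e\|\Delta_eF\|_p^2\Big)^{1/2},\qquad p\geq2 .
\end{equation}

\begin{Lemma}\label{lem:rank}
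Almost surely, $\nabla\chi(e)=\vartheta\,\nabla\chi^e(e)$ with a scalar $\vartheta$ between $1$ and $c_e'/c_e$.
\end{Lemma}
\begin{proof}
The function $\chi^e-\chi-(c_e-c_e')\nabla\chi^e(e)\,G_e$ is annihilated by $A$, and its $L^p$ norms grow at most logarithmically. By Lemma \ref{lem:interior} with $r\to\infty$ it is constant. Hence $\vartheta=1-(c_e-c_e')\nabla G_e(e)$. The effective resistance $\nabla G_e(e)$ lies in $[0,1/c_e]$.
\end{proof}

We introduce
\[
\Xi_e:=\frac1{\bar m}\E'\big[(c_e-c_e')\,\nabla\chi(e)\otimes\nabla\chi^e(e)\big],\qquad
\Xi^0_e:=\begin{cases}0&\text{(continuous time)},\\ 2(c_e-\E c_e)/\bar m&\text{(discrete time)}.\end{cases}
\]
By Lemma \ref{lem:rank} the matrix $\Xi_e$ is symmetric. It is centered, because exchanging $c_e$ and $c_e'$ changes the sign of the integrand. Let $(\fa,\fm)$ be a centered Gaussian pair, made of a symmetric matrix and a scalar, with covariance
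\begin{equation}\label{Q}
\sum_{e:\,e^-=0}\E\big[(\Xi_e,\Xi_e^0)\otimes\cN^{-1}(\Xi_e,\Xi_e^0)\big].
\end{equation}
We denote its expectation by $\mathbf E$. Only second moments will be used. One can think of $\fa$ and $\fm$ as the fluctuations of the conductivity and of the mass of a large box; the covariance of $\fa$ is of the type that appears in \cite{MoO,DGO}.

The operator $\cN^{-1}$ commutes with the symmetries of the lattice. Hence $(O\fa O^{T},\fm)$ has the law of $(\fa,\fm)$ for every signed permutation matrix $O$. We can therefore define numbers $\kappa,\rho,\mu$ and a function $W$ on the unit sphere by
\[
\mathbf E[\fa^2]=\kappa\,\mathrm{Id},\quad \mathbf E[\fm\fa]=\rho\,\mathrm{Id},\quad \mathbf E[\fm^2]=\mu,\quad W(\ell)=\mathbf E[(\ell\cdot\fa\ell)^2]-\frac\kappa d .
\]
In continuous time $\rho=\mu=0$.

\begin{Lemma}\label{lem:pos}
Suppose that $c_e$ is not a.s.\ constant. Then $\kappa>0$ and $W$ has positive mean on the sphere. In discrete time $\rho>0$.
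\end{Lemma}
\begin{proof}
Exchanging $c_e$ and $c_e'$ gives
\[
\E[(c_e-\E c_e)\tr\Xi_e]=\frac1{2\bar m}\E\E'\big[(c_e-c_e')^2\,\nabla\chi(e)\cdot\nabla\chi^e(e)\big].
\]
By Lemma \ref{lem:rank} the scalar product is nonnegative, and the event that it is positive does not depend on $c_e,c_e'$. This event has positive probability since $\E\nabla\chi(e)=\vec e$. So the display is positive. As $\cN^{-1}$ fixes $c_e-\E c_e$, we get $\rho>0$ in discrete time. In both models $\tr\Xi_e\not\equiv0$, hence $\mathbf E[(\tr\fa)^2]>0$ and $\kappa>0$. Finally, the spherical mean of $(\ell\cdot\fa\ell)^2$ is $((\tr\fa)^2+2\tr\fa^2)/(d(d+2))$. Thus the mean of $W$ is
\[
\frac{\mathbf E[(\tr\fa)^2]+(d-2)\kappa}{d(d+2)}>0.\qedhere
\]
\end{proof}

\section{Asymptotic velocity $v(h)$ and diffusion matrix $\Sigma(h)$}\label{sec:main}

Given $\theta$ and $h$, we always write
\[
\eta:=-\theta-2h,\qquad \xi:=\theta+h,\qquad \nu:=-\theta\cdot\eta=|\xi|^2-|h|^2 .
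\]
We define two homogeneous polynomials of degree four in $(\theta,h)$:
\begin{align*}
P_0&:=\mathbf E\big[(b\nu\fm-h\cdot\fa\theta)(b\nu\fm-h\cdot\fa\eta)\big]\\
&\phantom{:}=b^2\mu\nu^2+2b\rho\nu|h|^2+\mathbf E[(h\cdot\fa\theta)(h\cdot\fa\eta)],\\
P&:=P_0+\frac\kappa d\,\nu|\xi|^2 .
\end{align*}
For $r>0$ we set, with $\Gamma(\cdot)$ denoting Euler's function,
\[
S(r):=\frac{r^{d-2}}{b(4\pi)^{d/2}}\times\begin{cases}\Gamma(1-d/2)&d\text{ odd},\\[2pt] \dfrac{2(-1)^{d/2}}{(d/2-1)!}\,\log r&d\text{ even}.\end{cases}
\]

\begin{Theorem}\label{thm:exp}
In both models the following holds.
\begin{itemize}
\item[(i)] For every $\alpha\neq0$, $\Gamma_\alpha$ exists and is real analytic on $\R^d\setminus\{0\}$.
\item[(ii)] If $1\le|\alpha|\le d+1$, then $\Gamma_\alpha(0)$ exists too, and
\[
\Gamma_\alpha(h)-\partial^\alpha_\theta\big[S(|\theta+h|)\,P(\theta,h)\big]\Big|_{\theta=0}\quad\text{is of class }C^{d+2-|\alpha|}\text{ on }\R^d .
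\]
Here the second term is set equal to $0$ at $h=0$.
\end{itemize}
In particular, $v\in C^d(\R^d)$ and $\Sigma\in C^{d-1}(\R^d)$.
\end{Theorem}

The proof is given in Section \ref{sec:tails}. We now show that the regularity cannot be improved. For a unit vector $\ell$ and $\lambda\in\R$, let
\[
v_\parallel(\lambda):=\ell\cdot v(\lambda\ell),\quad \sigma^2_\parallel(\lambda):=\ell\cdot\Sigma(\lambda\ell)\ell,\quad \sigma_\perp^2(\lambda):=\tr\Sigma(\lambda\ell)-\sigma^2_\parallel(\lambda),
\]
and
\begin{gather*}
A_1:=4b\rho-2W(\ell),\qquad A_2:=(2d-3)A_1+8\Big(b^2\mu+\frac\kappa d\Big),\\
A_3:=4(d-1)b\rho+2W(\ell).
\end{gather*}

\begin{Theorem}\label{thm:sharp}
For every $\ell$ we have
\begin{equation}\label{rays}
\begin{split}
&v_\parallel(\lambda)-A_1\lambda^3S(|\lambda|)\in C^{d+1}(\R),\\
&\sigma^2_\parallel(\lambda)-A_2\lambda^2S(|\lambda|)\in C^{d}(\R),\qquad \sigma^2_\perp(\lambda)-A_3\lambda^2S(|\lambda|)\in C^{d}(\R).
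\end{split}
\end{equation}
Suppose moreover that the conductances are not a.s.\ constant.
\begin{itemize}
\item[(a)] In both models, for almost every $\ell$, $A_3\neq0$ and $\sigma_\perp^2$ has no derivative of order $d$ at $0$.
\item[(b)] In continuous time, for almost every $\ell$, $A_1\neq0$ and $v_\parallel$ has no derivative of order $d+1$ at $0$.
\item[(c)] In discrete time $A_1+A_3>0$ for every $\ell$. The conclusion of {\rm(b)} holds if $c_*$ exceeds a constant $c(d)<1$.
\item[(d)] If $d=2$, then in both models and for every $\ell$ we have $A_2>0$ and
\[
\sigma_\parallel^2(\lambda)=2b+\frac{A_2}{2\pi b}\,\lambda^2\log\frac1{|\lambda|}+O(\lambda^2),\qquad\lambda\to0 .
\]
\end{itemize}
\end{Theorem}

Since $v\in C^d$ and $v(0)=0$, by \eqref{poisson} all statements on $\Sigma$ in the two theorems also hold for $\Sigma_X$.

\begin{proof}
Take $h=\lambda\ell$ in Theorem \ref{thm:exp}. For $\theta=\ep\ell$ we have $\nu=\ep^2+2\ep\lambda$ and
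\[
P=(2b\rho-W(\ell))\lambda^2\nu+(b^2\mu+\kappa/d)\nu^2 .
\]
We differentiate $S(|\lambda+\ep|)P$ once and twice at $\ep=0$. Since $rS'(r)=(d-2)S(r)$, up to a multiple of $r^{d-2}$ when $d$ is even, this gives the first two claims in \eqref{rays}. For $\theta=\ep n$, with $n$ a unit vector orthogonal to $\ell$,
\[
P=\ep^2\lambda^2\big(2b\rho+\kappa/d-\mathbf E[(\ell\cdot\fa n)^2]\big)-2\ep\lambda^3\mathbf E[(\ell\cdot\fa n)(\ell\cdot\fa\ell)]+O(\ep^3),
\]
while $S(|\xi|)=S(|\lambda|)+O(\ep^2)$. We sum the second derivatives over an orthonormal basis of $\ell^\perp$ and use $\sum_n\mathbf E[(\ell\cdot\fa n)^2]=\kappa-\mathbf E[(\ell\cdot\fa\ell)^2]$. This gives the third claim.

The function $\lambda^2S(|\lambda|)$ has no derivative of order $d$ at $0$, and $\lambda^3S(|\lambda|)$ has none of order $d+1$. By Lemma \ref{lem:pos}, $A_3$ is a polynomial in $\ell$ with positive mean on the sphere, so it is nonzero almost everywhere. This proves (a). It also proves (b), because $A_1=-A_3$ when $\rho=0$.

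For (d), the bound $(\ell\cdot\fa\ell)^2\le|\fa\ell|^2$ gives $W\le\kappa/2$, whence $A_2\ge3\kappa>0$. The remainder in \eqref{rays} is even and $C^2$, which gives the expansion.

In (c) we have $A_1+A_3=4db\rho>0$. Now let $\ep:=1-c_*$ tend to $0$; all errors below are uniform in the law. The energy estimate for $\phi$ gives $\|\nabla\phi(e)\|_2\le C\ep$, so $\|\nabla\phi(e)\|_4\to0$ by (F1) and interpolation. The vector $z:=\E'[\nabla\chi^e(e)]$ is independent of $c_e$ and tends to $\vec e$ in $L^4$. By Lemma \ref{lem:rank}, both $\nabla\chi(e)$ and $\nabla\chi^e(e)$ equal $(1+O(\ep))z$. Therefore
\[
\bar m\,\Xi_e=(c_e-\E c_e)\,z\otimes z+O\big(\ep|z|^2\,\E'|c_e-c_e'|\big),
\]
and $\|\bar m\Xi_e-(c_e-\E c_e)\,\vec e\otimes\vec e\,\|_2^2=o(\Var c_e)$. By \eqref{Q},
\[
\mathbf E[(\ell\cdot\fa\ell)^2]=\bar m^{-2}\Var(c_e)\Big(\sum_i\ell_i^4+o(1)\Big).
\]
For small $\ep$ the polynomial $A_1$ is thus not constant on the sphere, and so it is nonzero almost everywhere.
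\end{proof}

\begin{Remark}\label{rem:open}
In discrete time the conclusion of {\rm(b)} can fail only if $W$ is exactly isotropic and equal to $2b\rho$. We do not know whether a non-constant law with this property exists.
\end{Remark}

\begin{Remark}
Our proofs use $d\geq 2$, but the formulas make sense for $d=1$ and can be compared with \cite{FS}. In discrete time put $y:=\E[c_e]\E[1/c_e]$, $x_+:=\Var(c_e)/\E[c_e]^2$ and $x_-:=\Var(1/c_e)/\E[1/c_e]^2$. Then $b=1/(2y)$, $\mu=x_+$, $\kappa=b^2x_-$, $\rho=(y-1)/(2y^2)$, $W=0$ and $S(r)=1/(2br)$. The singular terms of $v_\parallel$ and $\sigma^2_\parallel$ become
\[
\frac{y-1}{y^2}\,\lambda|\lambda|\qquad\text{and}\qquad\Big(\frac{2(x_++x_-)}{y}-\frac{y-1}{y^2}\Big)|\lambda| .
\]
These are the terms found in \cite{FS}. The second coefficient is called $a_1$ there, and its sign is left open. It is positive for every non-constant law, since $(y-1)/y\le\sqrt{x_+x_-}$ by the Cauchy--Schwarz inequality.
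\end{Remark}

\section{Long time tails}\label{sec:tails}

We set
\begin{align*}
K(t,\theta,h)&:=\partial_t^2\log Z(t,\theta,h),\\
M(t,\theta,h)&:=(4\pi bt)^{-d/2}\,\e^{-bt|\xi|^2}\Big(P_0(\theta,h)-\frac{\kappa\nu}{2bt}\Big).
\end{align*}
Note the scaling $M(t,\theta,h)=t^{-d/2-2}M(1,\sqrt t\,\theta,\sqrt t\,h)$.

\begin{Theorem}\label{thm:tail}
There is $\delta=\delta(d)>0$ such that, for all multi-indices $\alpha,\beta$, all $t\geq1$ and all $|h|\le1$,
\[
\big|\partial_\theta^\alpha\partial_h^\beta(K-M)(t,0,h)\big|\le C_{\alpha,\beta}\;t^{(|\alpha|+|\beta|-d-4-\delta)/2}.
\]
\end{Theorem}

\begin{Remark}
For $h=0$ and $|\alpha|=2$ we obtain the tail of the velocity autocorrelation, of the form predicted in \cite{EMDB}:
\[
\frac{d^2}{dt^2}\,\frac{\E[m(0)E_0|Y_t|^2]}{\bar m}=-\frac{d\kappa}{bt}\,(4\pi bt)^{-d/2}+O\big(t^{-(d+2+\delta)/2}\big).
\]
\end{Remark}

The theorem rests on two estimates. The first one covers times much larger than $|h|^{-2}$, and is proved in Appendix \ref{app:ren}. We write $L:=\max\{1,1/|h|\}$.

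\begin{Proposition}\label{prop:ren}
Given $H\geq 1$ there are $C,c$ such that the following holds for $0<|h|\le H$, $t\geq CL^2$ and complex $\theta$ with $|\theta|\le c/L$. We have $Z(t,\theta,h)\neq0$ and $|K(t,\theta,h)|\le C\e^{-ct/L^2}$.
\end{Proposition}

The second one is the core of the paper, and is proved in Section \ref{sec:key}. For large $R$ let $\varrho:=R^{-1}(\log R)^{-3}$.

\begin{Proposition}\label{prop:key}
There is $\delta=\delta(d)>0$ such that, for large $R$ and real $\theta,h$ with $|\theta|\le d\varrho$ and $|h|\le 2R^{-1}\log R$,
\[
|K(2R^2,\theta,h)-M(2R^2,\theta,h)|\le CR^{-d-4-\delta}.
\]
\end{Proposition}

\subsection{The tilted semigroup}
For fixed $h$ define
\[
k^\theta_t(x,y):=\e^{\theta\cdot(y-x)}\frac{P_x(Y_t=y)}{m(y)},\qquad T_t^\theta f(x):=\sum_yk_t^\theta(x,y)m(y)f(y),
\]
and $u_\theta(t,\cdot):=T^\theta_t1$. The generator of $T^\theta$ is $-m^{-1}\cA_\theta$, where
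\[
\cA_\theta f(x):=\sum_{y\sim x}c_{xy}\e^{h\cdot(y-x)}\big(f(x)-\e^{\theta\cdot(y-x)}f(y)\big).
\]
With $D_\theta f(e):=\e^{\theta\cdot\vec e/2}f(e^+)-\e^{-\theta\cdot\vec e/2}f(e^-)$, a direct computation gives
\begin{equation}\label{form}
\sum_x\zeta\,\cA_\theta f=\sum_ec_e\,D_\eta\zeta\,D_\theta f,\qquad\text{hence}\qquad k_t^\theta(x,y)=k_t^\eta(y,x).
\end{equation}
For bounded stationary fields $f,g$ put $Z_t(f,g):=\E[f(0)\,T_t^\theta g(0)]$. By \eqref{form} and translation invariance, $Z_t(mf,g)=\E[m(0)g(0)\,T^\eta_tf(0)]$. In particular
\begin{equation}\label{split}
Z(s+t,\theta,h)=\E\big[m(0)\,u_\eta(s,0)\,u_\theta(t,0)\big].
\end{equation}
The field $\sfd_\theta:=-m^{-1}\cA_\theta1$ is bounded, and $\sfd_\theta(x)$ depends only on the edges at $x$. We have
\begin{equation}\label{Zder}
Z=Z_t(m,1),\quad \partial_tZ=Z_t(m,\sfd_\theta)=Z_t(m\sfd_\eta,1),\quad\partial_t^2Z=Z_t(m\sfd_\eta,\sfd_\theta).
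\end{equation}

The next bounds hold in every environment and are proved in Appendix \ref{app:heat}. We write $\jb t:=\sqrt{1+t}$ and $r_t:=\min\{\jb t,L\}$, with $L=\infty$ if $h=0$.

\begin{Lemma}\label{lem:heat}
Let $|h|\le H$, $j\geq0$ and $a\geq1$. The constants may depend on $H,j,a$.
\begin{itemize}
\item[(a)] We have $E_x[\e^{|Y_t-x|/r_t}]\le \e^{C(1+t/r_t^2)}$ and
\[
|\partial_t^jP_x(Y_t=y)|\le Cr_t^{-d-2j}\min\big\{1,\ \e^{Ct/r_t^2-|y-x|/r_t}\big\}.
\]
\item[(b)] If $h\neq0$, then $E_x[\e^{-h\cdot(Y_t-x)}]\le C\e^{-ct/L^2}$ and
\[
E_x\Big[\exp\Big(a\sup_{t\le2L^2}|Y_t-x|/L\Big)\Big]\le C .
\]
\item[(c)] Let $h\neq0$ and $\tau\in[L^2,2L^2]$. Let $U$ be the set of sites within distance $3dL$ of a segment that starts at $x$ and has length at most $aL$. If $y$ is within distance $dL$ of the segment, then $P_x(Y_\tau=y,\ Y_{[0,\tau]}\subset U)\geq cL^{-d}$.
\end{itemize}
\end{Lemma}

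\subsection{Proof of Theorem \ref{thm:tail}}
Fix a real $h_0$ and let $h$ be complex and close to $h_0$. The jump rates are holomorphic in $h$, and their ratio to the rates at $h_0$ is $1+O(|h-h_0|)$. By Girsanov's formula, the holomorphic extension of $T_t^\theta g(0)$ is $E_0[\mathcal W\e^{\theta\cdot Y_t}g(Y_t)]$. Here the walk has field $h_0$, and the complex likelihood ratio $\mathcal W$ satisfies
\begin{equation}\label{girs}
E_0[\mathcal W]=1,\qquad E_0[|\mathcal W|^2]\le \e^{C|h-h_0|^2t}.
\end{equation}
By \eqref{Zder}, $K$ is holomorphic and bounded by a constant on any small polydisc around $(0,h_0)$ on which $E_0|\mathcal W\e^{\theta\cdot Y_t}-1|$ is uniformly small. We may assume that $t=2R^2$ is large.

Suppose that $|h_0|\le R^{-1}\log R$. By Lemma \ref{lem:heat}(a) and Jensen's inequality, for every fixed $a$,
\[
E_0[\e^{a\varrho|Y_t|}]\le\exp(Ca\varrho R\log^2R)\to1 .
\]
Together with \eqref{girs}, this shows that $K$ is bounded on the polydisc of radius $\varrho$ around $(0,h_0)$. The same is true of the holomorphic extension of $M$. At the real points of this polydisc Proposition \ref{prop:key} applies. Lemma \ref{lem:interp} then gives the claim, with a smaller $\delta$.

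Suppose that $|h_0|\geq R^{-1}\log R$. The jump rates are bounded, so $K$ is bounded on the polydisc of radius $c/t$. At its real points $|K|\le C\e^{-c\log^2R}$ by Proposition \ref{prop:ren}. By Lemma \ref{lem:interp}, every derivative of $K$ at $(0,h_0)$ decays faster than any power of $t$. The derivatives of $M$ do too, because of the factor $\e^{-bt|h_0|^2}$. \qed

\subsection{Proof of Theorem \ref{thm:exp}}
Whenever the integral below converges, $\Gamma_\alpha(h)$ exists and
\begin{equation}\label{integral}
\Gamma_\alpha(h)=\partial_t\partial_\theta^\alpha\log Z(1,0,h)+\int_1^\infty\partial_\theta^\alpha K(t,0,h)\,dt .
\end{equation}
The first term is analytic on $\R^d$.

(i) Fix $h_0\ne0$. The integrand is a polynomial in $1/\E[m(0)]$ and in derivatives of $Z$ at $\theta=0$. By \eqref{Zder} and \eqref{girs}, it is holomorphic and bounded by $C\e^{Ct}$ on a complex neighborhood of $h_0$ that does not depend on $t$. For real $h$ near $h_0$ it is bounded by $C\e^{-ct}$, by Proposition \ref{prop:ren} and Cauchy's estimate. By Lemma \ref{lem:interp} it is bounded by $C\e^{-ct/2}$ on a smaller complex neighborhood. Hence the integral is holomorphic there.

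(ii) By Theorem \ref{thm:tail}, $\int_1^\infty\partial_\theta^\alpha(K-M)(t,0,h)\,dt$ is of class $C^{d+2-|\alpha|}$ for $|h|<1$. By scaling, $|\partial^\alpha_\theta M(t,0,h)|\le Ct^{(|\alpha|-d-4)/2}$. So, for $|\alpha|\le d+1$, the integral of $\partial_\theta^\alpha M$ converges and is continuous in $h$ everywhere.

It remains to compute this integral for $h\ne0$. Up to an entire function of $z$, the integral $\int_1^\infty t^{-n}\e^{-zt}dt$ equals $\Gamma(1-n)z^{n-1}$ if $n$ is not an integer, and $(-1)^nz^{n-1}\log z/(n-1)!$ if $n$ is a positive integer. Thus, up to entire functions of $r^2$,
\[
\int_1^\infty\frac{\e^{-btr^2}}{(4\pi bt)^{d/2}}\,dt=S(r),\qquad\int_1^\infty\frac{\e^{-btr^2}}{(4\pi bt)^{d/2}}\,\frac{dt}{2bt}=-\frac{r^2}{d}S(r).
\]
Hence $\int_1^\infty M\,dt-S(|\xi|)P$ is entire in $(\theta,h)$, and (ii) follows from \eqref{integral}.

Finally, the singular term in (ii) is a sum of functions that are smooth off the origin and homogeneous of degree $d+2-|\alpha|$, possibly multiplied by $\log|h|$. It is therefore of class $C^{d+1-|\alpha|}$. \qed

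\section{Homogenization at the scale of the field}\label{sec:hom}

In this section and the next, $R$ is large, $\theta$ and $h$ are real, and
\[
|h|\le2R^{-1}\log R,\qquad\min\{|\theta|,|\eta|\}\le d\varrho .
\]
These conditions are symmetric in $\theta$ and $\eta$, so every statement remains true when the two are exchanged. The exchange fixes $\nu$ and turns $\xi$ into $-\xi$. Note that $R^2\nu\to0$. All times lie in $[0,5R^2]$.

For a random $F$ and a deterministic $a>0$, we write $F\prec a$, or $F=O_\prec(a)$, if
\[
\|F\|_p\le C_{p,\ep}R^\ep a\qquad\text{for all }p<\infty,\ \ep>0,
\]
uniformly in $R,\theta,h$ and in the times, sites and edges involved. This relation is preserved by products (H\"older), by sums and integrals (Minkowski), and by maxima over $R^C$ terms. For example, $\theta,\eta,h\prec R^{-1}$.

Let
\[
\Phi_t(x):=\exp\Big(-\frac{|x|}{2\jb t\log^2R}\Big),\qquad\Phi_t(e):=\Phi_t(e^-).
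\]
Then $\sum_x\Phi_t(x)\prec\jb t^d$. We have $\jb t/r_t\le C\log R$. Using Lemma \ref{lem:heat}(a) and $\min\{1,\e^z\}\le \e^{z/\log^2R}$, we get
\begin{equation}\label{kernel}
\partial_t^jk_t^\theta(x,y)\prec\jb t^{-d-2j}\Phi_t(y-x),\qquad\partial_t^ju_\theta(t,x)\prec\jb t^{-2j}.
\end{equation}
Indeed, if $|\theta|\le d\varrho$ the tilt is absorbed by half of the exponential decay. If $|\eta|\le d\varrho$ we use the symmetry \eqref{form}. The second bound follows from the first by summing over $y$.

\begin{Lemma}\label{lem:grad}
Let $1\le r\le3R$, and let $a>0$ be a deterministic function with $a(x)\le Ca(y)$ for $|x-y|\le r$. If $w\prec a$ and $\cA_\theta w\prec a/r^2$, then $D_\theta w(e)$ and $\nabla w(e)$ are $O_\prec(a(e^-)/r)$.
\end{Lemma}
\begin{proof}
Fix $\ep\in(0,1)$ and let $r':=\min\{r,R^{1-\ep}\}$. Put $f(x):=\e^{\theta\cdot(x-e^-)}w(x)$. Within distance $r'+1$ of $e^-$ the exponential is comparable to $1$. There $|\nabla f|$ is comparable to $|D_\theta w|$, and
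\begin{equation}\label{untwist}
|Af(x)|\le C|\cA_\theta w(x)|+C|h|\sum_{e'\ni x}|D_\theta w(e')| .
\end{equation}
Suppose that $D_\theta w\prec R^\sigma a/r$ on all edges, which is true for $\sigma=1$. Since $r'|h|\prec R^{-\ep}$, Lemma \ref{lem:interior} with radius $r'$ gives $D_\theta w\prec(R^\ep+R^{\sigma-\ep})a/r$. After finitely many iterations we get $D_\theta w\prec R^\ep a/r$, and $\ep$ is arbitrary. Finally, $\nabla w-D_\theta w\prec a/R$.
\end{proof}

From now on $u:=u_\theta$ and $k_t(y):=k_t^\theta(0,y)$. They solve $m\partial_tu=-\cA_\theta u$ and $m\partial_tk=-\cA_\eta k$. So \eqref{kernel} and Lemma \ref{lem:grad} give
\begin{equation}\label{gradients}
\nabla\partial_t^jk_t(e),\ D_\eta\partial_t^jk_t(e)\prec\jb t^{-d-1-2j}\Phi_t(e),\qquad D_\theta u(t,e)\prec\jb t^{-1}.
\end{equation}

We denote by $\partial$ the gradient in $\R^d$, and set
\[
g_t(y):=(4\pi bt)^{-d/2}\e^{-|y|^2/(4bt)},\qquad\hat g_t(y):=g_t(y-2bt\xi)=\e^{\xi\cdot y-bt|\xi|^2}g_t(y).
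\]

\begin{Lemma}\label{lem:weak}
Let $1\le r\le R$, and let $\psi:\R^d\to\R$ be deterministic with $|\partial^j\psi|\le Cr^{-j}$ for $0\le j\le3$. Put $\psi_t(x):=\e^{b\nu t}\int\hat g_t(y)\psi(x+y)\,dy$. Then
\[
T^\theta_t\psi(0)-\psi_t(0)\prec R^{5/2}r^{-3}.
\]
\end{Lemma}
\begin{proof}
Let $\sfp_s:=(\partial+\theta)\psi_s$. Then $\partial_s\psi_s=b(\partial-\eta)\cdot\sfp_s$. Moreover $\partial^j\sfp_s\prec r^{-1-j}$ for $j\le2$, and $\partial_s\sfp_s\prec r^{-3}$. Put $w_s:=\psi_s+\phi\cdot\sfp_s$ and $\zeta_s:=k_{t-s}$. In sums against $\zeta_s$ or its gradient, the logarithmic growth of $\phi$ is absorbed by $\Phi_{t-s}$.

The quantity $\sum_ym\zeta_sw_s$ equals $\psi_t(0)$ at $s=t$, and $T_t^\theta\psi(0)+O_\prec(1/r)$ at $s=0$. By \eqref{form} its derivative in $s$ is
\[
\sum_ym\zeta\,\partial_sw+\sum_ec_e\,D_\eta\zeta\,D_\theta w .
\]
Taylor's formula gives $D_\theta w(e)=\nabla\chi(e)\cdot\sfp(e^-)+O_\prec(r^{-2}\log(2+|e^-|))$. So, up to an error $O_\prec(r^{-3}+r^{-2}\jb{t-s}^{-1})$, the derivative is
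\begin{equation}\label{three}
\sum_ym\zeta\,\partial_s\psi_s+\bar a\sum_eD_\eta\zeta(e)\;\vec e\cdot\sfp(e^-)+\sum_eD_\eta\zeta(e)\;\sfq(e)\cdot\sfp(e^-).
\end{equation}
Summing by parts, the middle term is $-\bar m\sum_y\zeta\,\partial_s\psi_s+O_\prec(r^{-3})$. In the last term we write
\begin{align*}
D_\eta\zeta(e)\,\sfp(e^-)=\nabla(\zeta\sfp)(e)&+\zeta(e^+)\big(\e^{\eta\cdot\vec e/2}\sfp(e^-)-\sfp(e^+)\big)\\
&+\zeta(e^-)\big(1-\e^{-\eta\cdot\vec e/2}\big)\sfp(e^-).
\end{align*}
The gradient does not contribute, since $\nabla^*\sfq=0$. Hence, up to $O_\prec(r^{-3})$, \eqref{three} is a finite sum of terms $\sum_yV(y)\zeta(y)f(y)$. Here $f$ is deterministic, with $f\prec r^{-2}$ and $\nabla f\prec r^{-3}$, and $V$ is either $m-\bar m$ or a translate of a component of $\sfq$.

The average of $V$ over a cube of side $n\le R$ is $O_\prec(1/n)$. For $\sfq$ this follows from (F1). For $m-\bar m$ it follows from independence and $\E[m(0)]-\bar m=O(|h|^2)$. We partition $\Z^d$ into cubes of side $n=\lceil\jb{t-s}^{1/2}\rceil$ and freeze $\zeta f$ in each cube. By \eqref{kernel} and \eqref{gradients},
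\[
\sum_yV\zeta f\prec r^{-2}\Big(\frac1n+\frac n{\jb{t-s}}+\frac nr\Big).
\]
Integrating all errors over $s\in[0,t]$ proves the lemma.
\end{proof}

\begin{Lemma}\label{lem:two}
Let $\gamma:=1/(2d+8)$. For all $s$ and $x$,
\begin{equation}\label{uflat}
u(s,x)-\e^{b\nu s}\prec R^{-1/2}.
\end{equation}
For $t=R^2$ and $\bar k:=\e^{b\nu t}\hat g_t/\bar m$ we have
\begin{align}
k_t(y)-\bar k(y)&\prec R^{-d-\gamma},\label{lclt}\\
D_\eta k_t(e)-\nabla\chi(e)\cdot(\partial+\eta)\bar k(e^-)&\prec R^{-d-1-\gamma/2},\label{twok}\\
D_\theta u(t/2,e)-\e^{b\nu t/2}\,\nabla\chi(e)\cdot\theta&\prec R^{-1-\gamma/2}.\label{twou}
\end{align}
\end{Lemma}
\begin{proof}
Lemma \ref{lem:weak} with $\psi=1$ and $r=R$ gives \eqref{uflat}, by stationarity.

Next take $r=R^{1-\gamma}$ and $\psi=\Psi((\cdot-y)/r)$, where $\Psi$ is a smooth bump of integral one. Both $\nabla k_t$ and $\partial\bar k$ are $O_\prec(R^{-d-1})$, and $r^{-d}\sum m\psi=\bar m+O_\prec(1/r)$ by independence. Hence, up to errors $O_\prec(R^{-d-\gamma})$, we have $r^{-d}T^\theta_t\psi(0)=\bar mk_t(y)$ and $r^{-d}\psi_t(0)=\bar m\bar k(y)$. Since $R^{5/2}r^{-d-3}=R^{-d-\gamma}$, Lemma \ref{lem:weak} gives \eqref{lclt}.

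For the gradients, suppose that $w-\bar w\prec R^{-\gamma}$ and $\cA_\theta w\prec R^{-2}$, where $\bar w$ is deterministic and $\partial^j\bar w\prec R^{-j}$ for $0\le j\le2$. On the ball of radius $r=R^{1-\gamma/2}$ around $e^-$ consider
\[
f(x):=\e^{\theta\cdot(x-e^-)}w(x)-\bar w(e^-)-(\chi(x)-\chi(e^-))\cdot(\partial+\theta)\bar w(e^-).
\]
By Taylor's formula and (F1), $f\prec R^{-\gamma}+r^2R^{-2}+R^{-1}\prec R^{-\gamma}$. By \eqref{untwist}, Lemma \ref{lem:grad} and $A\chi=0$, we have $Af\prec R^{-2}$. Lemma \ref{lem:interior} yields $\nabla f(e)\prec R^{-1-\gamma/2}$. Therefore
\[
D_\theta w(e)-\nabla\chi(e)\cdot(\partial+\theta)\bar w(e^-)\prec R^{-1-\gamma/2}.
\]
We apply this to $w=u(t/2,\cdot)$ and, with $\eta$ in place of $\theta$, to $w=R^dk_t$.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}\label{sec:key}

\subsection{Reduction to a product of two small variables}
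Let $\Lambda:=\partial_t\log Z(2R^2,\theta,h)$. By \eqref{split}, $\Lambda$ does not change when $\theta$ and $\eta$ are exchanged. A tilde denotes multiplication by $\e^{-\Lambda s}$, where $s$ is the time variable. We set
\[
F_\theta(s,x):=\partial_s\tilde u_\theta(s,x),\qquad F:=F_\theta .
\]
The choice of $\Lambda$ makes $\partial_t\tilde Z$ vanish at time $2R^2$. Differentiating \eqref{split}, we obtain
\begin{gather}
\E\big[m(0)\,F(t,0)\,\tilde u_\eta(2R^2-t,0)\big]=0\qquad(0\le t\le 2R^2),\label{centered}\\
K(2R^2,\theta,h)=\frac{\E[m(0)F_\theta(R^2,0)F_\eta(R^2,0)]}{\tilde Z(2R^2,\theta,h)} .\label{product}
\end{gather}

We need a first bound on $F$. For a function $f$ on an interval of length $T$, with values in a Banach space, the Landau--Kolmogorov inequality reads
\[
T^j\sup\|f^{(j)}\|\le C_n\big(\sup\|f\|\big)^{1-j/n}\big(\sup\|f\|+T^n\sup\|f^{(n)}\|\big)^{j/n},\qquad j\le n.
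\]
We apply it in $L^p(\P)$, on $[s,2s+1]$ and with $n$ large. By \eqref{kernel} and \eqref{uflat},
\[
\partial_s^j\big(\e^{-b\nu s}u(s,x)-1\big)\prec R^{-1/2}\jb s^{-2j},\qquad s\le2R^2 .
\]
Multiplying by $m(x)$ and taking expectations, we find $\Lambda-b\nu\prec R^{-5/2}$. Hence, for $s\le 2R^2$,
\begin{equation}\label{apriori}
\tilde u-1\prec R^{-1/2},\qquad\partial_s^jF\prec R^{-1/2}\jb s^{-2-2j},\qquad D_\theta F\prec R^{-1/2}\jb s^{-3}.
\end{equation}
The last bound follows from Lemma \ref{lem:grad}, since $\cA_\theta F=-m(\partial_s+\Lambda)F$.

\subsection{Resampling one conductance}
For a function $\zeta$ of space and a function $w$ of space and time, let
\[
B_e(\zeta,w(s)):=(c_e-c_e')D_\eta\zeta(e)\,D_\theta w(s,e)+\sum_{y=e^\pm}(m-m^e)(y)\,\zeta(y)\,(\partial_s+\Lambda)w(s,y).
\]
We have $(m\partial_s+\cA_\theta)(u-u^e)=-(\cA_\theta-\cA_\theta^e)u^e-(m-m^e)\partial_su^e$. Duhamel's formula and \eqref{form} then give
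\[
(\tilde u-\tilde u^e)(t,0)=-\int_0^tB_e(\tilde k_s,\tilde u^e(t-s))\,ds .
\]
We differentiate in $t$ and split the integral at $t/2$. The result is
\begin{equation}\label{duhamel}
(F-F^e)(t,0)=-I_1(e)-I_2(e)-I_3(e),
\end{equation}
where
\begin{gather*}
I_1(e):=B_e(\tilde k_t,\tilde u^e(t/2)),\qquad I_2(e):=\int_0^{t/2}B_e(\tilde k_{t-s}-\tilde k_t,F^e(s))\,ds,\\
I_3(e):=\int_0^{t/2}B_e(\tilde k_s,F^e(t-s))\,ds .
\end{gather*}
The resampled environment has law $\P$, so all our bounds apply to it. For a family $I(e)$ we write $I\prec_2a$ if $(\sum_e\|I(e)\|_p^2)^{1/2}\le C_{p,\ep}R^\ep a$ for all $p$ and $\ep$.

Let $t\in[aR^2,R^2]$, with $a>0$ fixed. By \eqref{kernel}, \eqref{gradients} and \eqref{apriori}, $I_1(e)\prec R^{-d-2}\Phi_t(e)$ and
\[
I_2(e)\prec\Phi_t(e)\,R^{-1/2}\int_0^{t/2}s\big(R^{-d-3}\jb s^{-3}+R^{-d-2}\jb s^{-4}\big)ds\prec R^{-d-5/2}\Phi_t(e).
\]
Therefore
\begin{equation}\label{I12}
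I_1\prec_2R^{-d/2-2},\qquad I_2\prec_2R^{-d/2-5/2}.
\end{equation}

\begin{Claim}\label{claim}
For every fixed $a>0$ and all $t\in[aR^2,R^2]$, we have $F(t,0)\prec R^{-d/2-2}$ and $I_3\prec_2R^{-d/2-3}$.
\end{Claim}
\begin{proof}
Suppose that $F(t,0)\prec R^{-\sigma}$ on $[aR^2,R^2]$ for every fixed $a>0$. By \eqref{apriori} this holds for $\sigma=2$. The field $F$ is stationary, and $F(t/2+s)=\e^{-\Lambda s}T_s^\theta F(t/2)$. Differentiating at $s=t/2$ and using \eqref{kernel}, we get $\partial_tF\prec R^{-\sigma-2}$ on every such interval. Lemma \ref{lem:grad} then gives $D_\theta F\prec R^{-\sigma-1}$. Hence
\[
I_3(e)\prec R^{-\sigma-1}\int_0^{t/2}\jb s^{-d-1}\Phi_s(e)\,ds .
\]
Since $d\geq2$, Minkowski's inequality gives
\begin{equation}\label{I3}
I_3\prec_2R^{-\sigma-1}\int_0^{R^2}\jb s^{-d/2-1}ds\prec R^{-\sigma-1}.
\end{equation}
By \eqref{burk}, \eqref{duhamel}, \eqref{I12} and \eqref{I3},
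\[
F(t,0)-\E F(t,0)\prec R^{-d/2-2}+R^{-\sigma-1}.
\]
Moreover, \eqref{centered} and $\tilde u_\eta-1\prec R^{-1/2}$ imply $|\E F(t,0)|\le C\|F(t,0)-\E F(t,0)\|_2$. So $\sigma$ can be replaced by $\min\{\sigma+1,d/2+2\}$. After finitely many steps $\sigma=d/2+2$, and \eqref{I3} gives the bound on $I_3$.
\end{proof}

\subsection{The leading term}
From now on $t=R^2$, and $F_\theta,F_\eta$ are evaluated at $(t,0)$. Define
\[
H_\theta(e):=(\partial+\eta)\hat g_t(e^-)\cdot\Xi_e\theta+b\nu\,\hat g_t(e^-)\,\Xi_e^0 .
\]
We insert \eqref{lclt}--\eqref{twou} in $I_1$. We also use $(\partial_s+\Lambda)\tilde u^e(t/2)=b\nu+O_\prec(R^{-5/2})$ and, in discrete time, $(m-m^e)(e^\pm)=(c_e-c_e')(1+O(|h|))$. This gives
\[
\E'[I_1(e)]-H_\theta(e)\prec R^{-d-2-\gamma/2}.
\]
The Gaussian $\hat g_t$ is centered at distance $O(R\log R)$ from the origin, so both terms on the left are also $O_\prec(R^{-d-2}\Phi_t(e))$. We take the geometric mean of the two bounds. With \eqref{duhamel}, \eqref{I12} and Claim \ref{claim}, we conclude that
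\begin{equation}\label{leading}
\Delta_eF_\theta+H_\theta(e)\prec_2R^{-d/2-2-\gamma/4},\qquad H_\theta\prec_2R^{-d/2-2}.
\end{equation}

We next remove the weight $m(0)$ from \eqref{product}. Let $F_\theta^\circ$ be the average of $F_\theta$ over the $2d$ conductances at the origin. It is independent of $m(0)$. By \eqref{leading} and $H_\theta(e)\prec R^{-d-2}$,
\[
\|F_\theta-F_\theta^\circ\|_2\le\sum_{e\ni0}\|\Delta_eF_\theta\|_2\prec R^{-d/2-2-\gamma/4}.
\]
By \eqref{centered}, \eqref{apriori} and Claim \ref{claim}, $\E[m(0)F_\theta]\prec R^{-d/2-5/2}$. It follows that $\E F_\theta\prec R^{-d/2-2-\gamma/4}$. The same holds for $F_\eta$. Both $\tilde Z(2R^2,\theta,h)$ and $\E[m(0)]$ equal $\bar m+O_\prec(R^{-1/2})$. Thus \eqref{product}, and then \eqref{cov} and \eqref{leading}, give
\begin{align*}
K(2R^2,\theta,h)&=\Cov(F_\theta,F_\eta)+O_\prec(R^{-d-4-\gamma/4})\\
&=\sum_e\E\big[H_\theta(e)\,\cN^{-1}H_\eta(e)\big]+O_\prec(R^{-d-4-\gamma/4}).
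\end{align*}

It remains to evaluate the sum. Since $\xi+\eta=-h$,
\[
(\partial+\eta)\hat g_t(y)=\e^{\xi\cdot y-bt|\xi|^2}(\partial-h)g_t(y).
\]
In $H_\eta$ the vector $\xi$ is replaced by $-\xi$, so the factors $\e^{\pm\xi\cdot y}$ cancel. By stationarity and \eqref{Q}, the sum equals
\[
\e^{-2bt|\xi|^2}\sum_{y\in\Z^d}\mathbf E\Big[\big(\partial g_t\cdot\fa\theta+g_t\,(b\nu\fm-h\cdot\fa\theta)\big)\big(\partial g_t\cdot\fa\eta+g_t\,(b\nu\fm-h\cdot\fa\eta)\big)\Big](y).
\]
Replacing the sum by an integral costs $O_\prec(R^{-d-5})$. We have
\[
\int g_t^2=g_{2t}(0),\qquad\int g_t\,\partial g_t=0,\qquad\int\partial g_t\otimes\partial g_t=\frac{g_{2t}(0)}{4bt}\,\mathrm{Id},
\]
and $\mathbf E[\fa\theta\cdot\fa\eta]=-\kappa\nu$. We therefore obtain
\[
\e^{-2bt|\xi|^2}g_{2t}(0)\Big(P_0-\frac{\kappa\nu}{4bt}\Big)=M(2R^2,\theta,h).
\]
This proves Proposition \ref{prop:key} with any $\delta<\gamma/4$. \qed

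\appendix

\section{An interpolation lemma for analytic functions}

\begin{Lemma}\label{lem:interp}
Let $f$ be holomorphic on a polydisc of radius $r$ in $\mathbb C^n$ with real center $z_0$. Suppose that $|f|\le B_1$ on the polydisc and $|f|\le B_0\le B_1$ at its real points. For every $\ep\in(0,1)$ there is $c=c(\ep,n)>0$ such that $|f|\le B_0^{1-\ep}B_1^\ep$ on the concentric polydisc of radius $cr$. In particular,
\[
|\partial^\beta f(z_0)|\le C_{\beta,\ep}\,r^{-|\beta|}B_0^{1-\ep}B_1^{\ep}.
\]
\end{Lemma}
\begin{proof}
For $n=1$, apply the maximum principle to the subharmonic function $\log|f|$ on each half disc. The harmonic measure of the diameter tends to $1$ at the center. For general $n$, apply this to one variable at a time, with $\ep/n$ in place of $\ep$. The last bound is Cauchy's estimate.
\end{proof}

\section{Proof of Lemma \ref{lem:heat}}\label{app:heat}

We use the parabolic Harnack inequality of Delmotte \cite{D}. It holds at all scales for the constant speed walk on $\Z^d$ with loops, when the weights are bounded above and below. On a ball of radius $O(L)$ around $x$, the weights $c_e\e^{h\cdot(e^-+e^+-2x)}$ and the reversible measure $m(z)\e^{2h\cdot(z-x)}$ are bounded above and below. After adding loops and rescaling time by a constant, the inequality therefore applies to $Y$ in such balls. We combine it with Davies' method of exponential weights.

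For real $f$ we have
\[
D_\eta f\,D_\theta f=(D_{-h}f)^2-2(\cosh(\xi\cdot\vec e)-1)f(e^-)f(e^+),
\]
and $\sum_e(D_{-h}f)^2=\sum_e(\nabla f)^2+2\sum_i(\cosh h_i-1)\sum_xf^2$. By \eqref{form}, for bounded real $\xi$ the operator norm on $\ell^2(m)$ satisfies
\begin{equation}\label{davies}
\|T_t^\theta\|\le\exp\big(t(C|\xi|^2-c|h|^2)\big).
\end{equation}

Let $t\le2L^2$ and $r:=r_t$, so that $r$ is comparable to $\jb t$. Let $|\theta|\le a/r$. The functions $(s,x)\mapsto\e^{\theta\cdot x}k_s^\theta(x,y)$ and $(s,y)\mapsto\e^{\eta\cdot y}k^\theta_s(x,y)$ are nonnegative and caloric for $Y$. Two applications of the Harnack inequality give $k^\theta_t(x,y)\le Ck_{3t}^\theta(x',y')$ when $|x-x'|,|y-y'|\le cr$. Averaging over $x',y'$ and using \eqref{davies}, we get $k^\theta_t(x,y)\le Cr^{-d}$. For bounded $r$ this follows from \eqref{davies} alone.

Since $a$ is arbitrary, varying $\theta$ improves the bound to $Cr^{-d}\e^{-|x-y|/r}$. So $T_t^\theta$ has norm at most $Cr^{-d/2}$ from $\ell^1$ to $\ell^2$ and from $\ell^2$ to $\ell^\infty$. On complex functions, the form \eqref{form} with $\zeta$ the complex conjugate of $f$ differs from $\sum c_e|\nabla f|^2$ by $O(r^{-1}\|f\|\|\nabla f\|+r^{-2}\|f\|^2)$. Hence $m^{-1}\cA_\theta+Cr^{-2}$ is sectorial with a fixed angle. It is also bounded, and so $\|\partial_t^jT_t^\theta\|\le Cr^{-2j}$. We split the time into three equal parts, put the derivatives on the middle one, and optimize in $\theta$. This gives
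\begin{equation}\label{short}
|\partial_t^jP_x(Y_t=y)|\le C_{a,j}\,r_t^{-d-2j}\,\e^{-a|y-x|/r_t},\qquad t\le2L^2 .
\end{equation}

(a) The exponential moment follows from \eqref{short} and the Markov property. For $t>2L^2$ write $\partial_t^jT^0_t=T^0_{t-L^2}\,\partial_s^jT^0_s|_{s=L^2}$, and use \eqref{short} and the exponential moment.

(b) We have $E_x[\e^{-h\cdot(Y_t-x)}]=\sum_yk_t^{-h}(x,y)m(y)$. For $t\le2L^2$ this is bounded by \eqref{short}. For larger $t$ and $|\xi|\le 1/L$, the bounds above give $k_t^\theta(x,y)\le CL^{-d}\|T^\theta_{t-2L^2}\|$. Take $\xi$ in the direction of $y-x$, with $|\xi|=\ep/L$ and $\ep$ small. Then \eqref{davies} gives
\[
k_t^{-h}(x,y)\le CL^{-d}\,\e^{-ct/L^2-\ep|y-x|/L},
\]
and we sum over $y$. For the second bound, the strong Markov property and \eqref{short} give, for $t\le 2L^2$ and $z>0$,
\begin{equation}\label{maximal}
P_x\Big(\sup_{s\le t}|Y_s-x|>z\Big)\le2P_x(|Y_t-x|>z-Cr_t)\le C_a\e^{-az/r_t}.
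\end{equation}

(c) For bounded $L$ this follows from ellipticity. Otherwise, by \eqref{maximal}, the walk stays within distance $L$ of $x$ up to time $\ep L^2$ with probability at least $1/2$, for a small $\ep$. So the kernel killed outside $U$ is at least $cL^{-d}$ at time $\ep L^2$ and at some site near $x$. A Harnack chain of bounded length along the segment completes the proof. \qed

\section{Proof of Proposition \ref{prop:ren}}\label{app:ren}

Let $\ell:=h/|h|$, and call $\lev(x):=\ell\cdot x/L$ the level of $x$. Note that $1\le|h|L\le H$. Applying Lemma \ref{lem:heat}(b) on consecutive time intervals of length $L^2$, we get in every environment
\begin{equation}\label{ballistic}
P_x\Big(\inf_{s\geq t}\lev(Y_s-x)\le z\Big)\le C\exp\big(|h|Lz-ct/L^2\big),\qquad z\in\R .
\end{equation}
We fix a constant $J\geq10d$ so large that each of the following two events has probability at least $1/2$. The level never drops by $J$ below its initial value. The level stays within $J/2$ of its initial value up to time $2L^2$.

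\subsection{Marked steps and cuts}
Write $t=n\tau$ with $n$ an integer and $\tau\in[L^2,2L^2]$. We call \emph{step} the path of $Y$ on an interval $[(i-1)\tau,i\tau]$. Let $U_x$ be the set of sites within distance $3dL$ of the segment $[x,x+6JL\ell]$, and let $V:=\{z\in\Z^d:|z-6JL\ell|\le dL\}$.

A step from $x$ to $y\in x+V$ that stays in $U_x$ is \emph{marked}, by an independent coin, with probability
\[
\frac{p_0}{|V|\,P_x(Y_\tau=y,\ Y_{[0,\tau]}\subset U_x)} .
\]
By Lemma \ref{lem:heat}(c) this is at most $1$ for a small constant $p_0>0$. Other steps are never marked. In every environment a step is marked with probability $p_0$, and its displacement is then uniform on $V$. A marked step gains at least $5J$ levels.

We record the whole path of an unmarked step, and only the endpoints of a marked one. The quenched weight of a recorded trajectory is the product of the weights of its steps. It depends only on edges whose level is within $J$ of the interval of levels spanned by the trajectory. Indeed, $U_x$ matters only for steps that end in $x+V$.

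A marked step from $x$ to $y$ is a \emph{cut} of a recorded trajectory if all earlier positions have level at most $\lev(x)+J$ and all later ones have level at least $\lev(y)-J$.

\begin{Claim}\label{claim:cut}
In every environment, a trajectory of $n$ steps has no cut with probability at most $C\e^{-cn}$.
\end{Claim}
\begin{proof}
It suffices to show that the index of the first cut of the infinite trajectory has an exponential tail. We make trials at stopping times $s_1=0,s_2,\dots$ at which the level equals its running maximum. Trial $k$ succeeds if:
\begin{itemize}
\item the level stays within $J/2$ of $\lev(Y_{s_k})$ until the next multiple of $\tau$;
\item the following step is marked;
\item afterwards, the level never drops by $J$ below that of the endpoint of this step.
\end{itemize}
A success produces a cut. Given the past it has probability at least $p_0/4$. A failure is detected at a stopping time, and $s_{k+1}$ is the first time from then on at which the level equals its running maximum.

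Measure times and levels from $(s_k,Y_{s_k})$, and let $z\geq1$. By \eqref{ballistic}, a failure is detected after time $\ep zL^2$ with probability at most $C\e^{-c\ep z}$. By Lemma \ref{lem:heat}(b), the level exceeds $C_1\ep z$ before that time with probability at most $C\e^{-\ep z}$, if $C_1$ is large. By \eqref{ballistic}, for small $\ep$ the level at time $zL^2$ is at most $C_1\ep z$ with probability at most $C\e^{-cz}$. Outside these three events, a failure implies $s_{k+1}-s_k\le zL^2$.

Hence, for a small $c>0$, the conditional expectation of $\e^{c(s_{k+1}-s_k)/L^2}\mathbf 1_{\{\text{trial $k$ fails}\}}$ is at most $1-p_0/8$. Summing over the number of failures proves the claim.
\end{proof}

\subsection{The renewal equation}
Remove all cuts from a trajectory that has at least one. What remains is a sequence of pieces, some of which may have no steps. Every piece but the first stays at most $J$ levels below its starting point. Every piece but the last stays at most $J$ levels above its endpoint.

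Whenever pieces with these two properties are joined by marked steps, each piece lies at least $3J$ levels above the previous one. This has two consequences. First, the joining steps are cuts, and a step inside a piece is a cut of the whole trajectory exactly when it is a cut of that piece. So trajectories correspond bijectively to sequences of such pieces without cuts, joined by marked steps. Second, the weights of different pieces depend on disjoint sets of edges, and are therefore independent under $\P$.

Let $f,g$ be bounded stationary fields whose values at $x$ depend only on the edges at $x$. By translation invariance we obtain the identity of power series
\begin{equation}\label{renewal}
\sum_{n\geq0}Z_{n\tau}(f,g)\,z^n=\mathsf N_{f,g}(z)+\frac{\mathsf A_f(z)\,\mathsf B_g(z)}{1-\mathsf I(z)} .
\end{equation}
Here $\mathsf N$ counts trajectories without cuts, and $\mathsf B$ counts last pieces. The series $\mathsf A$ and $\mathsf I$ count first and intermediate pieces, each followed by a marked step. All carry the annealed weight multiplied by $\e^{\theta\cdot(\text{displacement})}$. By Claim \ref{claim:cut}, Lemma \ref{lem:heat}(b) and the Cauchy--Schwarz inequality, their $n$-th coefficients are at most $C\e^{-cn}$ for complex $|\theta|\le c/L$. So the four series are holomorphic and uniformly bounded for $L|\theta|\le c$ and $|z|\le\e^{c}$.

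Take first $\theta=0$. For $f=g=1$ the left side of \eqref{renewal} is $1/(1-z)$ and all coefficients are nonnegative, which forces $\mathsf I(1)=1$. Then $\mathsf I'(1)\geq1$. The coefficient of $z$ in $\mathsf I$ is $p_0$, so $\mathrm{Re}(1-\mathsf I(z))\geq p_0(1-\mathrm{Re}\,z)$ on the unit disc. It follows that $|1-\mathsf I(z)|\geq c|1-z|$ for $|z|\le\e^{c_1}$, with a small constant $c_1>0$.

By Rouch\'e's theorem, for small $L|\theta|$ the function $1-\mathsf I$ has exactly one zero $z_\theta=1+O(L|\theta|)$ in this disc, and it stays bounded away from $0$ on the boundary. The residue theorem gives
\begin{equation}\label{residue}
Z_{n\tau}(f,g)=z_\theta^{-n}\Big(\frac{\mathsf A_f(z_\theta)\,\mathsf B_g(z_\theta)}{z_\theta\,\mathsf I'(z_\theta)}+O(\e^{-cn})\Big).
\end{equation}
For $g=1$ and $f\in\{1,m\}$, the fraction equals $\E[f(0)]$ at $\theta=0$. It is therefore bounded away from zero for small $L|\theta|$, and $Z\neq0$ for $n\geq C$. By \eqref{Zder},
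\[
K=\frac{Z_t(m\sfd_\eta,\sfd_\theta)\,Z_t(m,1)-Z_t(m\sfd_\eta,1)\,Z_t(m,\sfd_\theta)}{Z_t(m,1)^2}.
\]
The main term of \eqref{residue} is a function of $f$ times a function of $g$, so it cancels in the numerator. Hence $|K|\le C\e^{-cn}$, which proves Proposition \ref{prop:ren}. \qed

\begin{Remark}\label{rem:clt}
Fix $h\neq0$ and $\tau$. By \eqref{residue}, for $f=1$ and for $f=m$, the function $\log Z_{n\tau}(f,1)+n\log z_\theta$ is bounded on a complex neighborhood of $\theta=0$, uniformly in large $n$. Taking $\theta$ imaginary and of order $n^{-1/2}$ gives the annealed CLT for $Y$ under both weights, first along multiples of $\tau$ and then for all times. The centering and the covariance are the gradient and the Hessian of $-\tau^{-1}\log z_\theta$ at $0$, that is, $v(h)$ and $\Sigma(h)$.
\end{Remark}

\end{document}
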